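# The Mahler measure of the Jones polynomial and hyperbolic volume: a sharp inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Champanerkar and Kofman proved that the Mahler measure of the Jones polynomial converges under twisting, as hyperbolic volume does. We prove that every hyperbolic link satisfies $\mathrm m(V_L)\ll \operatorname{vol}(L)\log^2(2+\operatorname{span}V_L)$, where $\mathrm m$ is the logarithmic Mahler measure. We deduce a uniform version of their theorem, in which the limiting Mahler measure is bounded in terms of the limiting volume. We also show that the inequality is sharp up to a constant. In particular, under general Dehn surgery the volume can converge while the Mahler measure tends to infinity.

## 1. Introduction

For a nonzero rational function $f$, let $\mathrm m(f)$ and $\mathrm m^+(f)$ be the means of $\log|f|$ and $\log^+|f|$ over the unit circle or torus. The constants in $\ll$ and $O(\cdot)$ are absolute.

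### Previous results

Let $L_p$ be obtained from a link $L$ by $p$ full twists on the strands encircled by an unknot $U$. The main theorem of Champanerkar and Kofman [CK1, Theorem 2.2] is that $\mathrm m(V_{L_p})\to\mathrm m(P)$ for a two-variable polynomial $P$. They compare this with Thurston's theorem that $\operatorname{vol}(L_p)\to\operatorname{vol}(L\cup U)$, and they raise the problem of relating the two quantities. The following is known.

* Cai and Todd [CT] gave another proof of convergence. Shoji [Sh] recently proved an analogue for the $Q$-polynomial.
* Bounded twist number implies bounded Mahler measure (Silver, Stoimenow and Williams [SSW]; Stoimenow [St]). In fact $\mathrm m(V_L)$ is at most $\log 8$ times the twist number [CK2]. With Lackenby's theorem [La], this gives $\mathrm m(V_L)\ll\operatorname{vol}(L)$ for *alternating* hyperbolic links. The known volume bounds from Jones coefficients also need diagrammatic hypotheses; see [FKP].
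* Detcherry and Kalfagianni [DK] bounded the growth rate of the Turaev–Viro invariants by a multiple of the volume. That result is asymptotic in the level and gives no bound on a fixed Jones polynomial.
* For the error $\mathrm m(P(A,A^p))-\mathrm m(P)$, Condon [Co] has an asymptotic expansion for a fixed generic $P$. The general bounds in [DH, BGMP] have exponents that deteriorate with the number of terms of $P$.

To my knowledge, no inequality between $\mathrm m(V_L)$ and volume was known for general hyperbolic links. Nor was it known whether bounded volume forces bounded Mahler measure.

### New results

Let $\tau(L)$ be the least number of tetrahedra in a partially ideal triangulation of the exterior of a link $L'\supseteq L$. Here "partially ideal" means that interior vertices are allowed. The Jørgensen–Thurston theorem ([Th, §5.11], [KR], [DK, Theorem 2.4]) gives
$$\tau(L)\ll\operatorname{vol}(X)\tag{1}$$
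whenever the exterior of $L$ is a hyperbolic manifold $X$ or a Dehn filling of one.

**Theorem 1.** *Let $L\subset S^3$ be any link and let $d=\operatorname{span}V_L$. Then $\mathrm m^+(V_L)\ll\tau(L)\log^2(d+2)$. In particular, every hyperbolic link satisfies*
$$\mathrm m(V_L)\le \mathrm m^+(V_L)\ll \operatorname{vol}(L)\,\log^2(d+2).$$
*More generally, a colored Jones polynomial $J$ of $L$ with colors at most $N$ satisfies $\mathrm m^+(J)\ll\tau(L)\log^2(\operatorname{span}J+N+2)$.*

The next theorem strengthens the main theorem of [CK1].

**Theorem 2.** *Let $s\ge2$. Suppose $L$ has at most $s$ components and a diagram with at most $s$ crossings, in which $U$ encircles at most $s$ parallel strands. Then there is $P\in\mathbb Z[A^{\pm1},x]$ such that*
$$|\mathrm m(V_{L_p})-\mathrm m(P)|\ll \frac{s^3\log|p|}{|p|}\qquad(|p|>14s).$$
*If $L\cup U$ is hyperbolic, then*
$$\mathrm m(P)\le\sup_{p\in\mathbb Z}\mathrm m(V_{L_p})\ll\operatorname{vol}(L\cup U)\log^2 s .$$

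Let $\Phi(v,c)$ be the maximum of $\mathrm m(V_K)$ over hyperbolic knots with volume at most $v$ and crossing number at most $c$.

**Theorem 3.**

(a) *There is $v_0$ such that, for all $v\ge v_0$ and $c\ge v_0v$,*
$$v\log^2(c/v)\ll\Phi(v,c)\ll v\log^2c .$$

(b) *There is a sequence of hyperbolic knots in $S^3$, obtained by Dehn filling one hyperbolic link along slopes that all tend to infinity, for which the volumes converge and $\mathrm m(V)\to\infty$.*

(c) *In Theorem 2 one can have $s\to\infty$ and $\mathrm m(P)\gg\log^2s$, with $L\cup U$ hyperbolic of bounded volume.*

Part (a) determines the order of $\Phi$ for $v_0\le v\le c^{1-\varepsilon}$ and $c$ large. A gap remains only when $v=c^{1-o(1)}$. Since $\operatorname{span}V_K\le c$, it follows that Theorem 1 is sharp in the volume and the span simultaneously.

Finally, [CK1, Theorem 2.5] says that the roots of $V_{L_p}$ approach the unit circle. We obtain a statement for all hyperbolic links.

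**Corollary 4.** *Let $L$ be hyperbolic, and let $\alpha_1,\dots,\alpha_d$ be the nonzero roots of $V_L$. For every arc $I$ of arguments,*
$$\sum_i\big|\log|\alpha_i|\big|\ll\operatorname{vol}(L)\log^2(d+2),\qquad \Big|\#\{i:\arg\alpha_i\in I\}-\frac{|I|d}{2\pi}\Big|\ll\sqrt{d\operatorname{vol}(L)}\,\log(d+2).$$
*So the roots equidistribute on the unit circle along any sequence with $d\to\infty$ and $\operatorname{vol}=o(d/\log^2d)$.*

The idea of estimating a Turaev–Viro state sum on a Jørgensen–Thurston triangulation comes from [DK]. At one root of unity of order $r$, it gives a bound exponential in $r$. The new step is to average the logarithm over all Galois conjugates, which replaces $r$ by $\log^2r$, and then to take $r$ polynomial in the span. The examples in Theorem 3 are built from cables of twist knots.

## 2. Conventions

Write $f\doteq g$ if $f=\pm A^kg$. Put
$$\mathrm e(\theta)=e^{2\pi i\theta},\qquad \{j\}=A^{2j}-A^{-2j},\qquad [j]=\{j\}/\{1\},\qquad \delta=-[2],$$
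and define $\{j\}!$ and $[j]!$ as usual. A nonzero integer Laurent polynomial $f$ has $\mathrm m(f)\ge0$, so
$$\mathrm m^+(1/f)=\mathrm m^+(f)-\mathrm m(f)\le\mathrm m^+(f).\tag{2}$$

We use standard skein theory [Li, Chapters 13–14]. The bracket of the empty link is $1$. Thus $\langle L\rangle\doteq\delta\,V_L(A^{-4})$ and $\mathrm m(\langle L\rangle)=\mathrm m(V_L)$.

The skein module of the solid torus is $\mathbb Z[A^{\pm1}][z]$. It has the basis $S_0=1$, $S_1=z$, $S_{j+1}=zS_j-S_{j-1}$. A full twist multiplies $S_j$ by $(-1)^jA^{j(j+2)}$, and the standard embedding in $S^3$ gives $\langle S_j\rangle=(-1)^j[j+1]$. The colored Jones polynomial $J_{L,\mathbf n}$ is the bracket of $L$ with its components decorated by the $S_{n_i}$.

## 3. Analytic lemmas

We use two elementary facts.

* The mean of a function over $r$ equally spaced points of the circle differs from its integral by at most its total variation divided by $r$.
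* If $f$ has span at most $D$, where $D\geq1$, then the circle splits into at most $2D$ arcs on which $|f|$ is monotone. This is because $|f|^2$ is a trigonometric polynomial of degree at most $D$.

**Lemma 5.** *If $f\ne0$ has span at most $D$, where $D\ge1$, and $r\ge6D^2$, then*
$$\mathrm m^+(f)\le1+\frac2r\sum_{a=1}^{r-1}\log^+|f(\mathrm e(a/r))|.$$

*Proof.* Let $u(\theta)=\log^+|f(\mathrm e(\theta))|$. Factoring $f$ gives $\max|f|\le2^De^{\mathrm m(f)}$ on the circle, so $\max u\le D+\mathrm m^+(f)$. The variation of $u$ is at most $2D\max u$. Allowing also for the omitted point $a=0$, we get
$$\mathrm m^+(f)\le\frac1r\sum_{a=1}^{r-1}u(a/r)+\frac{3D}{r}\big(D+\mathrm m^+(f)\big).$$
The last term is at most $\frac12+\frac12\mathrm m^+(f)$. ∎

The next lemma is a uniform form of the Boyd–Lawton theorem. The truncation argument follows Lawton [Law].

**Lemma 6.** *Let $P(A,x)\neq0$ be a Laurent polynomial with at most $k$ terms and with span at most $D$ in $A$, where $D\geq1$. For $|p|>D$,*
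$$|\mathrm m(P(A,A^p))-\mathrm m(P)|\ll kD\,\frac{\log|p|}{|p|}.$$

*Proof.* We use the Turán–Nazarov inequality [Na]. There is an absolute $\kappa\ge1$ with the following property. If $f=\sum a_jA^j$ has at most $k$ terms, and a subset $E$ of the circle has normalized measure $|E|>0$, then
$$\sum|a_j|\le(\kappa/|E|)^{k-1}\sup_E|f|.$$

Scale $P$ so that the moduli of its coefficients sum to $1$. Since $|p|>D$, the same then holds for $f_\omega(A)=P(A,\omega A^p)$ whenever $|\omega|=1$. So for $y>0$, the set where $|f_\omega|\le e^{-y}$ has measure at most $\kappa e^{-y/k}$.

Put $u=\log|P|\le0$ and $u_T=\max(u,-T)$, with $T=k\log|p|$. Then
$$0\le\int(u_T-u)(A,\omega A^p)\,dA\le\int_T^\infty\kappa e^{-y/k}\,dy=\frac{\kappa k}{|p|},$$
where $dA$ is Haar measure. Averaging over $\omega$ gives the same bound for the integral of $u_T-u$ over the torus.

For fixed $x$, the function $u_T(\cdot,x)$ has variation at most $2DT$. Hence
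$$\int u_T(A,A^p)\,dA=\int\frac1{|p|}\sum_{A^p=x}u_T(A,x)\,dx$$
differs from the integral of $u_T$ over the torus by at most $2DT/|p|$. Adding the three errors proves the lemma. ∎

The next two lemmas are the source of the factor $\log^2$. They concern Sudler products, whose size is well known to be governed by rational approximation; see for example [AB]. For $0<\rho<1$ put
$$F(\theta)=\log|1-\mathrm e(\theta)|,\qquad F_\rho(\theta)=\log|1-\rho\,\mathrm e(\theta)|=-\sum_{h\ge1}\frac{\rho^h}{h}\cos2\pi h\theta .$$
For $|w|=1$ we have $|1-\rho w|^2=(1-\rho)^2+\rho|1-w|^2$. Therefore
$$F\le F_\rho+\tfrac12\log(1/\rho).\tag{3}$$

**Lemma 7.** *Let $r$ be an odd prime. For a primitive $2r$-th root of unity $A$, put $H(A)=\max_{0\le k<r}\big|\log|\{k\}!|\big|$. The mean of $H(A)$ over all such $A$ is $O(\log^2r)$.*

*Proof.* Write $A^4=\mathrm e(b/r)$. Then $b$ runs over $1,\dots,r-1$, and $\log|\{k\}!|=\sum_{j\le k}F(jb/r)$. Since $|\{k\}!\,\{r-1-k\}!|=r$, we have $H(A)=\max_k\log|\{k\}!|$.

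Apply (3) with $\rho=e^{-1/r}$ and sum the geometric series in $j$. This gives
$$H(A)\le\frac12+\sum_{r\mid h}\frac{\rho^h}{h}\,r+\sum_{r\nmid h}\frac{\rho^h}{h}\cdot\frac1{2\|hb/r\|},$$
where $\|\cdot\|$ is the distance to $\mathbb Z$. The first sum is $O(1)$. For $r\nmid h$, the mean of $1/\|hb/r\|$ over $b$ is $O(\log r)$. Finally, $\sum_h\rho^h/h=O(\log r)$. ∎

**Lemma 8.** *For large $n$, $\mathrm m^+(\{n\}!)\gg\log^2n$.*

*Proof.* Take $\rho=e^{-1/n}$ and $G(\theta)=\sum_{j\le n}F_\rho(j\theta)$. The function $F-F_\rho$ has mean zero, so (3) gives $\|F-F_\rho\|_{L^1}\le1/n$. Hence
$$\mathrm m^+(\{n\}!)\ge\int_0^1\max(G,0)\,d\theta-1 .$$

Let $\theta=a/b+y$, where $1\le a\le b\le n^{1/4}$, $\gcd(a,b)=1$ and $0<y\le1/n$. These arcs are disjoint modulo $1$. Both the sup norm of $F_\rho$ and its variation over a period are $O(\log n)$. So for each residue $i$ modulo $b$, comparison with a Riemann sum of step $by$ gives
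$$\sum_{j\le n,\ j\equiv i}F_\rho(j\theta)=\frac1{by}\int_0^{ny}F_\rho(ia/b+u)\,du+O(\log n).$$
Now sum over $i$, using $\sum_iF_\rho(ia/b+u)=F_{\rho^b}(bu)$:
$$G(\theta)=-\frac1{2\pi b^2y}\sum_{h\ge1}\frac{\rho^{bh}\sin(2\pi hbny)}{h^2}+O(b\log n).$$

Suppose the fractional part of $bny$ lies in $[5/8,7/8]$. For large $n$, the negative of the series is then at least
$$\rho^b/\sqrt2-(\pi^2/6-1)>0.06 .$$
Also $1/(b^2y)\ge n^{1/2}$, while the error term is $O(n^{1/4}\log n)$. Hence $G(\theta)\ge1/(200b^2y)$ for these $y$.

The arc at $a/b$ therefore contributes at least
$$\frac1{200b^2}\sum_{\nu=0}^{b-1}\log\frac{\nu+7/8}{\nu+5/8}\ge\frac{\log b}{800b^2}.$$
The lemma follows because $\sum_{b\le n^{1/4}}\varphi(b)b^{-2}\log b\gg\log^2n$. ∎

## 4. Proofs of Theorem 1 and Corollary 4

Choose $L'\supseteq L$ whose exterior has a partially ideal triangulation with $\tau=\tau(L)$ tetrahedra. Let $\nu$ be the number of interior vertices. Let $r\ge5$ be prime, let $A$ be any primitive $2r$-th root of unity, and put $\eta^2=|\{1\}|^2/r\le1$.

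We use the formula of Detcherry, Kalfagianni and Yang [DKY, Theorems 1.1(2) and 2.9]; see [DK, Theorem 3.2] for triangulations with interior vertices. It states that
$$\eta^2\sum_{0\le n_i\le(r-3)/2}|J_{L',\mathbf n}(A)|^2=\eta^{2\nu}\sum_{\text{colorings}}\ \prod(\text{edge, face and tetrahedron weights}).\tag{4}$$
The identities for the different $A$ are Galois conjugates of one another.

A coloring assigns an element of $\{0,2,\dots,r-3\}$ to each edge. The colors $i,j,k$ of each face must satisfy the triangle inequalities and $\sigma=(i+j+k)/2\le r-2$. Up to sign, the three kinds of weight are
$$[i+1],\qquad \frac{[i]!\,[j]!\,[k]!}{[\sigma+1]!\,[\sigma-i]!\,[\sigma-j]!\,[\sigma-k]!},$$
$$\frac{\prod_{a,b}[Q_b-\sigma_a]!}{\prod_{e=1}^6[i_e]!}\sum_{y=\max\sigma_a}^{\min Q_b}\frac{(-1)^y[y+1]!}{\prod_{a=1}^4[y-\sigma_a]!\prod_{b=1}^3[Q_b-y]!}.$$
Here the $i_e$ are the six colors of a tetrahedron, the $\sigma_a$ are the half-sums over its faces, and the $Q_b$ are the half-sums over its quadrilaterals.

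Terms with $y+1\ge r$ vanish. In the remaining terms every factorial has argument less than $r$. Substitute $[k]!=\{k\}!/\{1\}^k$. In each weight, all powers of $\{1\}=\{1\}!$ cancel except one. Counting factors of the form $(\{k\}!)^{\pm1}$, we find that:

* an edge weight is a product of $3$ factors;
* a face weight is a product of $8$ factors;
* a tetrahedron weight is a signed sum of at most $r$ products of $27$ factors.

There are at most $6\tau$ edges and exactly $2\tau$ faces. So the right side of (4) is at most $r^{7\tau}e^{61\tau H(A)}$.

Every term on the left side of (4) is nonnegative. Give the components of $L'\setminus L$ the color $0$, and use $\eta^{-2}\le re^{2H(A)}$. For a colored Jones polynomial $J$ of $L$ with colors at most $N\le(r-3)/2$, we obtain
$$\log^+|J(A)|\le4\tau\log r+32\,\tau H(A).\tag{5}$$

Let $D=1+\operatorname{span}_AJ$ and $R=\max(6D^2,2N+3)$, and choose a prime $r\in[R,2R]$. The primitive $2r$-th roots of unity are the numbers $-\mathrm e(a/r)$ with $1\le a<r$. Apply Lemma 5 to $J(-A)$, then (5) and Lemma 7. This gives
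$$\mathrm m^+(J)\ll\tau\log^2r\ll\tau\log^2(\operatorname{span}J+N+2).$$

For the ordinary Jones polynomial, take $J=\langle L\rangle$, which has span $4d+4$. By (2), $\mathrm m^+(V_L)\le\mathrm m^+(J)+\log2$. Together with (1), this proves Theorem 1. ∎

For Corollary 4, let $a_0,a_d$ be the extreme coefficients of $V_L$. They are nonzero integers. Jensen's formula gives
$$\sum_i\big|\log|\alpha_i|\big|=2\,\mathrm m(V_L)-\log|a_0a_d|\le2\,\mathrm m(V_L).$$
Soundararajan's form of the Erdős–Turán inequality [So] bounds the angular discrepancy by $\frac8\pi\big(d\cdot\mathrm m^+(V_L/\sqrt{|a_0a_d|})\big)^{1/2}$. Both estimates now follow from Theorem 1. ∎

## 5. Proof of Theorem 2

The exterior of $U$ is a solid torus, and the given diagram is an annular diagram of $L$ in it. Each Kauffman state contributes $A^a\delta^bz^i$ with $|a|\le s$, $b\le2s$ and $i\le s$. The parity of $i$ is the same for all states. So the class of $L$ is $\sum_{j\le s}b_j(A)S_j$, where $b_j\in\mathbb Z[A^{\pm1}]$ and only one parity of $j$ occurs. Put
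$$P(A,x)=\sum_jb_j(A)\,\langle S_j\rangle\,x^{j(j+2)}.\tag{6}$$
Then $\langle L_p\rangle\doteq P(A,A^p)$, which is the twisting formula of [CK1].

The exponents of $A$ in $P$ lie in $[-7s,7s]$, so $P$ has $O(s^2)$ terms. Lemma 6 gives the first assertion.

Now suppose $L\cup U$ is hyperbolic. The exterior of $L_p$ is a Dehn filling of the exterior of $L\cup U$. By (1), $\tau(L_p)\ll\operatorname{vol}(L\cup U)$ for all $p$.

Let $p_0=15s^4$. For $|p|\le p_0$ the span of $V_{L_p}$ is $O(s^6)$, so Theorem 1 gives $\mathrm m(V_{L_p})\ll\operatorname{vol}(L\cup U)\log^2s$. For $|p|\ge p_0$, the first assertion gives
$$\mathrm m(V_{L_p})=\mathrm m(P)+O(1)=\mathrm m(V_{L_{p_0}})+O(1).$$
This proves the second assertion. ∎

## 6. Cables of twist knots

Let $C\cup U$ be the Whitehead link. Performing $p$ full twists along $U$ turns $C$ into the twist knot $C_p$. We choose the chirality as in [Ma], so that $C_{-1}$ is the figure-eight knot. Twisting preserves the zero framing, because the linking number is zero.

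Let $K_{n,p}$ be the $(n,1)$-cable of $C_p$. Its pattern is the closure of the braid $\sigma_1\cdots\sigma_{n-1}$. Put $K_n=K_{n,n^7}$.

**Proposition 9.** *For large $n$, $\mathrm m(V_{K_n})\gg\log^2n$.*

*Proof.* As in (6),
$$J_{C_p,n}=\sum_{l=0}^nw_{n,l}\,A^{4l(l+1)p}\qquad\text{for all }p,$$
with $w_{n,l}\in\mathbb Z[A^{\pm1}]$. By Vandermonde's determinant, the coefficients in such an expansion are unique over $\mathbb Q(A)$. We claim that
$$w_{n,0}\doteq\frac{[(n+1)^2]}{[n+1]},\qquad w_{n,n}\doteq[2n+1]\,\{n\}!\,.\tag{7}$$

For the first formula, fuse the two $n$-colored strands passing through $U$. Twisting multiplies the channel of color $2l$ by $A^{4l(l+1)p}$. In the channel $l=0$ the strands are cut and capped off, with coefficient $1/\langle S_n\rangle$. What remains is a Hopf link with both colors $n$, whose bracket is $\doteq[(n+1)^2]$.

For the second formula, use the Habiro–Masbaum formula [Ma, §§3 and 5]:
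$$J_{C_p,n}=\frac{(-1)^n}{\{1\}}\sum_{j=0}^nA^{j(j+3)}\prod_{i=-j}^{j}\{n+1+i\}\sum_{l=0}^j(-1)^lA^{4l(l+1)p}\frac{\{2l+1\}\,\{j\}!}{\{j+l+1\}!\,\{j-l\}!}.$$
Only $j=n$ contributes to $l=n$, and this gives (7).

Let $\beta_n$ be the skein class of the closure of $\sigma_1\cdots\sigma_{n-1}$. Then $\beta_1=z$ and $\beta_2=AS_2-A^{-3}$. Resolving the last crossing gives $\beta_n=Az\beta_{n-1}-A^2\beta_{n-2}$ for $n\ge3$. Hence
$$\beta_n=A^{n-1}(S_n-A^{-4}S_{n-2}).$$
So the polynomial (6) for the family $K_{n,p}$ is
$$P_n\doteq\sum_{l=0}^na_l\,x^{4l(l+1)},\qquad a_0=w_{n,0}-A^{-4}w_{n-2,0},\qquad a_n=w_{n,n}.$$

By (7), $|a_0|\le2n$ on the unit circle. Also $a_0\ne0$, since at $A=1$ its two terms have moduli $n+1$ and $n-1$. Apply Jensen's formula in $x$, and then (2):
$$\begin{aligned}\mathrm m(P_n)&\ge\int\log\max(|a_0|,|a_n|)\,dA\\&\ge\mathrm m^+(\{n\}!)-\mathrm m^+(1/a_0)-\mathrm m^+(1/[2n+1])\\&\ge\mathrm m^+(\{n\}!)-2\log(2n+1).\end{aligned}$$
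By Lemma 8, $\mathrm m(P_n)\gg\log^2n$.

The first assertion of Theorem 2 applies with $s=O(n^2)$ and $p=n^7$. It gives $\mathrm m(V_{K_n})=\mathrm m(P_n)+O(1)$. ∎

## 7. Proof of Theorem 3

The knots $K_n$ are satellites. We will band $k$ copies of $K_n$ to an unknot so that the result is hyperbolic, has volume $O(k)$, and keeps the Mahler measure of the copies.

### 7.1. A fixed hyperbolic link

Let $O\subset S^3$ be the vertical axis together with $\infty$. Let $Z$ be a round horizontal circle about $O$, and let $\Pi$ be a closed half-plane bounded by $O$. In a ball $B$ disjoint from $Z\cup\Pi$, place $C\cup U$ and a disc $\Delta$ that is bounded by $U$ and meets $C$ twice.

Use the zero framing to identify a thin neighborhood of $C$ with $S^1\times D^2$. In it, take the annulus and the circle
$$R=S^1\times[\tfrac14,\tfrac34],\qquad K_*=\{1\}\times\{|w|=\tfrac12\}.$$
The circle $K_*$ crosses $R$ once. Put $\Lambda=\partial R\cup U\cup O$.

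A compact orientable Haken manifold other than a ball is called *excellent* if it is irreducible, boundary-irreducible, atoroidal and anannular. We use two results of Myers [My, Theorem 1.1 and Lemma 2.1].

1. In a compact connected orientable 3-manifold with no boundary spheres, every proper arc is homotopic rel endpoints to an arc with excellent exterior.
2. Suppose that cutting $X$ along a proper two-sided surface $\Sigma$ gives an excellent manifold $Y$. Suppose that each component of $\Sigma$ has negative Euler characteristic, and that the two copies of $\Sigma$ and the rest of $\partial Y$ are incompressible in $Y$. Then $X$ is excellent.

By the first result, there is an arc $\gamma$ from $K_*$ to $Z$ such that $K_*\cup\gamma\cup Z\cup\Lambda$ has excellent exterior $Y$. Let $K'$ be a band sum of $K_*$ and $Z$ along $\gamma$. Let $\Delta'$ be a small disc that crosses the band outside $B\cup\Pi$ and meets $K'$ twice. Put $W=\partial\Delta'$, and let $X$ be the exterior of $K'\cup W\cup\Lambda$.

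**Claim.** *$X$ is hyperbolic.*

Cut $X$ along the pair of pants $\Delta'\cap X$. The result is the exterior of $K'\cup\Delta'\cup\Lambda$. This is homeomorphic to $Y$, as one sees by stretching a neighborhood of $\Delta'$ along the band.

The genus-two component of $\partial Y$ consists of two pairs of pants and three annuli. Each of these is $\pi_1$-injective in that component, hence in $Y$. The other components of $\partial Y$ are incompressible tori. By Myers's second result $X$ is excellent, and so it is hyperbolic by Thurston's theorem. This proves the claim.

All these choices are now fixed, with $K'$ transverse to $R$, $\Delta$ and $\Pi$.

### 7.2. The knots

Let $g$ and $g'$ be the full twists along $\Delta$ and $\Delta'$. Let $h$ be the annulus twist along $R$, as in [Os]: cut along $R$, rotate one side once in the $S^1$ direction, and reglue. These are homeomorphisms of the exteriors of $U$, $W$ and $\partial R$, respectively.

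The curve $h^n(K_*)$ lies on the torus $S^1\times\{|w|=\frac12\}$ and runs $n$ times longitudinally and once meridionally. Choose the direction of $h$ so that this curve is $K_{n,0}$. Then $g^{n^7}h^n(K_*)=K_n$. Define
$$K'_{n,q}=g^{n^7}h^n(g')^q(K').$$

The exterior of $K'_{n,q}\cup O$ is a Dehn filling of $X$. The slopes are $\pm1/n^7$ on $U$, $\pm1/n$ on the two components of $\partial R$, and $\pm1/q$ on $W$.

The twists are supported away from $\Pi$, so $K'_{n,q}$ has linking number $\pm1$ with $O$. Its preimage in the $k$-fold cyclic cover of $S^3$ branched over $O$ is therefore a knot in $S^3$. Call this knot $\widetilde K_{k,n,q}$.

Now also fill $O$, with orbifold coefficient $(k,0)$. By the hyperbolic Dehn surgery theorem ([Th, §5.8], [DM]), the resulting orbifold is hyperbolic with volume at most $v_1:=2\operatorname{vol}(X)$ once $k,n,q$ exceed a fixed constant. The complement of $\widetilde K_{k,n,q}$ is a $k$-fold cover of this orbifold. Hence
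$$\widetilde K_{k,n,q}\text{ is hyperbolic and }\operatorname{vol}(\widetilde K_{k,n,q})\le kv_1.\tag{8}$$

Next we count crossings in an annular diagram around $O$. The map $h^n$ replaces each of the boundedly many strands crossing $R$ by a strand running $n$ times along $R$. This gives a diagram with $O(n^2)$ crossings and $O(n)$ strands through $\Delta$. The twists along $\Delta$ add $O(n^9)$ crossings, and those along $\Delta'$ add $2q$. Thus $K'_{n,0}$ has an annular diagram with $O(n^9)$ crossings, and
$$\widetilde K_{k,n,q}\text{ has crossing number }O\big(k(n^9+q)\big).\tag{9}$$

### 7.3. Their Mahler measure

**Proposition 10.** *For large $n$ there is $q=q(n)\asymp n^{36}$ such that, for every $k\ge1$,*
$$\mathrm m(V_{\widetilde K_{k,n,q}})\ge k\big(\mathrm m(V_{K_n})-4\big).$$

*Proof.* Cut $K'_{n,q}$ along $\Pi$. This gives a tangle with $\ell$ endpoints on each side, where $\ell=|K'\cap\Pi|$ is fixed. The knot $\widetilde K_{k,n,q}$ is the closure of the $k$-th power of this tangle.

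Let $E$ be the cup-cap element of the Temperley–Lieb algebra $TL_2$. Then
$$\sigma_1^{2q}=A^{-6q}\,\delta^{-1}\big(E+A^{8q}(\delta-E)\big).\tag{10}$$
So, up to a monomial, the class of our tangle in $TL_\ell$ is $\delta^{-1}T$, where
$$T=T_0+A^{8q}T_1.$$
Here $T_0$ and $T_1$ are obtained from $K'_{n,0}$ by inserting $E$ and $\delta-E$ at $\Delta'$.

Let $\pi_j$ be the standard representations of $TL_\ell$, indexed by $0\le j\le\ell$ with $j\equiv\ell\pmod 2$. They are defined over $\mathbb Z[A^{\pm1}]$. The closure of any $\xi\in TL_\ell$ in the solid torus is $\sum_j\operatorname{tr}\pi_j(\xi)\,S_j$. Indeed, closure is a trace on the split semisimple algebra $TL_\ell\otimes\mathbb Q(A)$, and a minimal idempotent in block $j$ closes to $S_j$. Therefore
$$\mathrm m(V_{\widetilde K_{k,n,q}})=\mathrm m(Q),\qquad Q=A^{2\ell}\sum_j\langle S_j\rangle\operatorname{tr}\big(\pi_j(T)^k\big).$$

Multiply $T_0$ and $T_1$ by a suitable common power of $A$. By the crossing count above, there is then an integer $D\asymp n^9$ with the following property. Every entry of every $\pi_j(T_i)$ is a polynomial of degree at most $D$, and the moduli of its coefficients sum to at most $e^D$. Set $q=D^4$. Then $Q$ is a polynomial in $A$.

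*The spectrum of $T_0$.* Inserting $E$ cuts the band of $K'$, and the cut link is isotopic to $K_*\cup Z$ in the complement of $\Lambda$. Hence the closure of $T_0$ is isotopic, in the solid torus, to the core $Z$ together with a copy of $K_n$ in a disjoint ball. Its class is $\lambda S_1$, with $\lambda\doteq\langle K_n\rangle$.

Lifting this isotopy to the cyclic covers shows that $T_0^k$ closes to $\lambda^kS_1$ for every $k\geq1$. Thus $\operatorname{tr}\big(\pi_j(T_0)^k\big)$ equals $\lambda^k$ for $j=1$ and $0$ otherwise. It follows that $\lambda$ is a simple eigenvalue of $\pi_1(T_0)$, and that all other eigenvalues of all the $\pi_j(T_0)$ are zero. Also, $\lambda$ is a nonzero integer polynomial of degree at most $D$.

*Perturbation on a smaller circle.* The interval $[e^{-2/D},e^{-1/D}]$ has length at least $1/(2D)$. So it contains a number $\rho$ at distance at least $1/(5D^2)$ from the modulus of every root of $\lambda$. On the circle $|A|=\rho$ we have
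$$|\lambda|\ge(5D^2)^{-D}\ge e^{-D^2},\qquad|A^{8q}|\le e^{-8D^3},\qquad|\delta|\ge4/D .$$

The matrices have fixed size. So, on this circle and for large $D$, the characteristic polynomials of $\pi_j(T)/\lambda$ and $\pi_j(T_0)/\lambda$ differ by at most $e^{-D^3}$ in each coefficient. By Rouché's theorem, $\pi_1(T)/\lambda$ has one eigenvalue within $D^{-2}$ of $1$. All other eigenvalues of the $\pi_j(T)/\lambda$ have modulus at most $D^{-2}$. Hence, for every $k\ge1$,
$$|Q|\ge|A^{2\ell}\lambda^k|\Big(|\delta|(1-D^{-2})^k-O(D^{-2k})\Big)\ge|A^{2\ell}\delta|\,\big(|\lambda|/2\big)^k .$$

Let $\mathrm m_\rho$ denote the mean of $\log|\cdot|$ on $|A|=\rho$. For a polynomial $f$, Jensen's formula gives
$$\mathrm m(f)+\deg f\cdot\log\rho\le\mathrm m_\rho(f)\le\mathrm m(f).$$
In particular $\mathrm m_\rho(\lambda)\ge\mathrm m(\lambda)-2$, and $\mathrm m_\rho(A^{2\ell}\delta)\ge-1$ for large $D$. We conclude that
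$$\mathrm m(Q)\ge\mathrm m_\rho(Q)\ge-1+k\big(\mathrm m(\lambda)-2-\log2\big)\ge k\big(\mathrm m(V_{K_n})-4\big).\qquad∎$$

### 7.4. Conclusion

Write $\widetilde K_{k,n}=\widetilde K_{k,n,q(n)}$. Combine (8), (9) and Propositions 9 and 10. For all large $k$ and $n$, this knot is hyperbolic and satisfies
$$\operatorname{vol}\le kv_1,\qquad\text{crossing number}\le\kappa_1kn^{36},\qquad\mathrm m(V)\gg k\log^2n,$$
where $\kappa_1$ is an absolute constant.

**(a)** Take $k=\lfloor v/v_1\rfloor$, and let $n$ be the largest integer with $\kappa_1kn^{36}\le c$. If $v_0$ is large enough, then $k$ and $n$ are large, $k\gg v$, and $\log n\gg\log(c/v)$. This gives the lower bound. The upper bound follows from Theorem 1 and $\operatorname{span}V_K\le c$.

**(b)** Fix a large $k$. Filling only $O$, with coefficient $(k,0)$, shows that the preimage of $K'\cup W\cup\partial R\cup U$ in the branched cover is a hyperbolic link. The exterior of $\widetilde K_{k,n}$ is obtained by filling all but one of its components, along slopes that tend to infinity with $n$. The volumes converge by Thurston's theorem, while $\mathrm m(V_{\widetilde K_{k,n}})\gg\log^2n$.

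**(c)** Repeat §7.1 with $O$ omitted from $\Lambda$. Put $L=K'_{n,0}$, and use $W$ as the twisting circle. For large $n$, the Dehn surgery theorem shows that $L\cup W$ is hyperbolic with bounded volume. We may take $s\asymp n^9$. By (10), the coefficient of $x^0$ in the polynomial (6) is $\doteq\delta^{-1}\langle Z\sqcup K_n\rangle\doteq\langle K_n\rangle$. Jensen's formula and Proposition 9 give $\mathrm m(P)\ge\mathrm m(V_{K_n})\gg\log^2s$. ∎

## References

Theorem numbers in [DK] and [DKY] refer to the arXiv versions.

[AB] C. Aistleitner, B. Borda, *Quantum invariants of hyperbolic knots and extreme values of trigonometric products*, arXiv:2006.08578.

[BGMP] F. Brunault, A. Guilloux, M. Mehrabdollahei, R. Pengo, *Limits of Mahler measures in multiple variables*, Ann. Inst. Fourier 74 (2024).

[CT] X. Cai, R. Todd, *A cellular basis for the generalized Temperley–Lieb algebra and Mahler measure*, arXiv:1306.2585.

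[CK1] A. Champanerkar, I. Kofman, *On the Mahler measure of Jones polynomials under twisting*, Algebr. Geom. Topol. 5 (2005), 1–22.

[CK2] A. Champanerkar, I. Kofman, *On links with cyclotomic Jones polynomials*, Algebr. Geom. Topol. 6 (2006), 1655–1668.

[Co] J. Condon, *Asymptotic expansion of the difference of two Mahler measures*, arXiv:1111.0241.

[DK] R. Detcherry, E. Kalfagianni, *Gromov norm and Turaev–Viro invariants of 3-manifolds*, arXiv:1705.09964.

[DKY] R. Detcherry, E. Kalfagianni, T. Yang, *Turaev–Viro invariants, colored Jones polynomials and volume*, arXiv:1701.07818.

[DH] V. Dimitrov, P. Habegger, *Galois orbits of torsion points near atoral sets*, arXiv:1909.06051.

[DM] W. Dunbar, R. Meyerhoff, *Volumes of hyperbolic 3-orbifolds*, Indiana Univ. Math. J. 43 (1994).

[FKP] D. Futer, E. Kalfagianni, J. Purcell, *Jones polynomials, volume, and essential knot surfaces: a survey*, arXiv:1110.6388.

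[KR] T. Kobayashi, Y. Rieck, *A linear bound on the tetrahedral number of manifolds of bounded volume (after Jørgensen and Thurston)*, Contemp. Math. 560 (2011).

[La] M. Lackenby, *The volume of hyperbolic alternating link complements*, Proc. London Math. Soc. 88 (2004), 204–224.

[Law] W. Lawton, *A problem of Boyd concerning geometric means of polynomials*, J. Number Theory 16 (1983), 356–362.

[Li] W. B. R. Lickorish, *An Introduction to Knot Theory*, Springer, 1997.

[Ma] G. Masbaum, *Skein-theoretical derivation of some formulas of Habiro*, Algebr. Geom. Topol. 3 (2003), 537–556.

[My] R. Myers, *Excellent 1-manifolds in compact 3-manifolds*, Topology Appl. 49 (1993), 115–127.

[Na] F. Nazarov, *Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type*, St. Petersburg Math. J. 5 (1994), 663–717.

[Os] J. Osoinach, *Manifolds obtained by surgery on an infinite number of knots in $S^3$*, Topology 45 (2006).

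[Sh] K. Shoji, *On the Mahler measure and root distribution of the Q-polynomial of links*, arXiv:2609.05200.

[SSW] D. Silver, A. Stoimenow, S. Williams, *Euclidean Mahler measure and twisted links*, Algebr. Geom. Topol. 6 (2006), 581–602.

[So] K. Soundararajan, *Equidistribution of zeros of polynomials*, Amer. Math. Monthly 126 (2019), 226–236.

[St] A. Stoimenow, *Non-triviality of the Jones polynomial and the crossing numbers of amphicheiral knots*, arXiv:math/0606255.

[Th] W. Thurston, *The Geometry and Topology of Three-Manifolds*, Princeton lecture notes, 1979.
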